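# From resistance inequalities to ballistic motion of driven tracers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a tracer pulled by a constant force through the symmetric exclusion process on $\mathbb Z^d$ has a non-zero velocity and Gaussian fluctuations, for every non-zero force and every $d$, except for nearest-neighbor jumps on $\mathbb Z$. We also determine the order of the slowdown cost, and prove the Einstein relation for $d\ge2$.

**Exclusion process with a driven tracer.** Let $\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be a finite symmetric set which generates $\mathbb Z^d$, and let $\ell=\max_{z\in\mathcal N}|z|$. We exclude the single case $d=1$, $\mathcal N=\{-1,1\}$. Let $p$ and $q_0$ be even functions, positive on $\mathcal N$ and zero elsewhere. Given a *force* $\lambda\in\mathbb R^d$, set
$$q(z)=q_0(z)e^{\lambda\cdot z}.$$
Every choice of positive nearest-neighbor rates has this form.

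A configuration is a pair $(X,\eta)\in\mathbb Z^d\times\{0,1\}^{\mathbb Z^d}$ with $\eta(X)=1$, and the particle at $X$ is the *tracer*. The generator is
$$
\begin{aligned}
(\mathcal LF)(X,\eta)={}&\sum_{\{x,y\}\not\ni X}p(y-x)\,[F(X,\eta^{xy})-F(X,\eta)]\\
&+\sum_z q(z)(1-\eta(X+z))\,[F(X+z,\eta^{X,X+z})-F(X,\eta)],
\end{aligned}
$$
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. Fix $\rho\in(0,1)$. Under $\mathbb P=\mathbb P^\lambda$ we have $X_0=0$, and the other sites are initially occupied independently with probability $\rho$.

We construct the process from a Poisson clock of rate $p(y-x)$ on each bond $\{x,y\}$, and a clock of rate $q(z)$ for the tracer's attempts to jump by $z$. Place one label, called an *agent*, on each site. Two agents are exchanged whenever their bond rings. This includes the bonds at the tracer, whose rings leave $\eta$ unchanged. Thus each agent is a random walk with rates $p$, whatever the tracer does.

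An agent is *touched* when it sits at the tracer's site or at the target of an attempt, and is *marked* from then on. An unmarked agent still carries its initial occupation value. Let $\mathcal F_t$ be generated by the clocks up to time $t$ and the initial values of the agents marked by then. At a finite stopping time $S$, conditionally on $\mathcal F_S$, the unmarked agents carry independent Bernoulli$(\rho)$ values.

Constants $c,C$ may change from line to line and depend on $p,q_0,\rho,\lambda$. We write $\varepsilon(u)$ for any bound of the form $C\exp(-u^c)$. The transition function $p_u$ of an agent satisfies, for $u\ge1$ and $z\in\mathcal N$,
$$p_u(x)\le p_u(0)\asymp u^{-d/2},\qquad |p_u(x+z)-p_u(x)|\le Cu^{-(d+1)/2}.\tag{1}$$
An agent travels distance $a$ within time $u$ with probability at most $C\exp(-c\min(a,a^2/u))$; see [13].

**Analysis on the punctured lattice and the process seen from the tracer.** Give $V=\mathbb Z^d\setminus\{0\}$ the conductances $p(y-x)$. This network is connected. Indeed, $a,b\in\mathcal N$ with $b\ne-a$ are joined through $a+b$, and $a$ is joined to $-a$ through a third element of $\mathcal N$.

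Let $R(x,y)$ be the effective resistance in $V$, that is, the infimum of the resistances in finite subnetworks. Rerouting flows of $\mathbb Z^d$ along paths of bounded length in $V$, the classical estimates [16] give, for $|x|,|y|\le n$,
$$R(x,y)\le Cr(n),\qquad r(n)=\begin{cases}n,&d=1,\\ \log(1+n),&d=2,\\ 1,&d\ge3.\end{cases}\tag{2}$$

The *environment* $\xi_t(x)=\eta_t(X_t+x)$, $x\in V$, is a Markov process. Let $\nu$ be the Bernoulli$(\rho)$ measure on $\{0,1\}^V$, and $\|\cdot\|$ the norm of $L^2(\nu)$. For $\lambda=0$ the environment makes two kinds of moves $b$, each with a map $T_b$ and a rate $c_b$:

- A bond $b=\{x,y\}\subset V$ has $T_b\xi=\xi^{xy}$ and $c_b=p(y-x)$. Its reverse move is $\bar b=b$.
- A jump $b=z\in\mathcal N$ has $T_z\xi=\xi\circ\theta_z$ and $c_z=q_0(z)(1-\xi(z))$. Here $\theta_z$ is the bijection of $V$ with $\theta_zx=x+z$ for $x\neq-z$ and $\theta_z(-z)=z$. Its reverse move is $\bar b=-z$.

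Each $T_b$ preserves $\nu$, and $c_{\bar b}\circ T_b=c_b$. With $\nabla_bf=f\circ T_b-f$, the generator $L_0=\sum_bc_b\nabla_b$ is therefore reversible, with Dirichlet form $\mathcal E(f)=\frac12\sum_b\nu[c_b(\nabla_bf)^2]$. Let $\mathcal E^{\rm ex}$ be the part of this sum coming from bonds.

Chen's *moving particle lemma* [3, Theorem 1.1], derived from the octopus inequality [2], states that on every finite connected network
$$\tfrac12\,\nu\big[(f(\xi^{xy})-f(\xi))^2\big]\le R(x,y)\,\mathcal E^{\rm ex}(f)\quad\text{for all vertices }x,y.\tag{3}$$
It extends to $V$ by conditioning on the sites outside a finite subnetwork.

We also need vector fields. Let $\mathcal H$ be the Hilbert space of families $\varphi=(\varphi_b)$, with $\varphi_b$ defined on $\{c_b>0\}$, such that $\varphi_{\bar b}\circ T_b=-\varphi_b$ and
$$\|\varphi\|_{\mathcal H}^2=\tfrac12\nu\big[|\varphi|^2\big]<\infty,\qquad |\varphi|^2:=\sum_bc_b\varphi_b^2.$$
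A function is *local* if it depends on finitely many sites. A field is local if it has finitely many non-zero components, all local. For a local field put $\operatorname{div}\varphi=\sum_bc_b\varphi_b$, so that $\nu[f\operatorname{div}\varphi]=-\langle\nabla f,\varphi\rangle_{\mathcal H}$.

For $w\in\mathbb R^d$ let $\omega^w$ be the field equal to $w\cdot z$ on the jump $z$ and to $0$ on bonds. Define a symmetric matrix $D$ by
$$w\cdot Dw=2\inf_{u\text{ local}}\|\omega^w+\nabla u\|_{\mathcal H}^2.\tag{4}$$
This is the limiting covariance of the undriven tracer [7, 10, 18]. For $q_0=p$ it is the self-diffusion matrix.

**Limit theorems.** A driven tracer piles up particles in front of itself. Our first result says that this jam never reduces its velocity to zero.

**Theorem 1 (Ballistic law of large numbers and invariance principle).** *Let $\lambda\ne0$. There is a deterministic vector $v=v(\lambda)$ with $\lambda\cdot v>0$ such that $X_t/t\to v$ almost surely. Moreover, as $n\to\infty$, the process $n^{-1/2}(X_{nt}-ntv)$ converges in law, in the Skorokhod topology, to a Brownian motion with positive definite covariance.*

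The cost of stopping the tracer is governed by the resistance at the diffusive scale.

**Theorem 2 (Slowdown).** *Let $\lambda\neq0$. For large $t$,*
$$\frac{ct}{r(\sqrt t)}\le-\log\mathbb P(\lambda\cdot X_t\le0)\le\frac{Ct}{r(\sqrt t)}.$$
*The order is thus $\sqrt t$ for $d=1$, $t/\log t$ for $d=2$, and $t$ for $d\ge3$.*

For weak forces the velocity is determined by the undriven system.

**Theorem 3 (Einstein relation).** *If $d\ge2$, then $v(\lambda)=D\lambda+o(|\lambda|)$ as $\lambda\to0$.*

**Outline of the proofs.** Landim, Olla and Volchan [12] showed that in the excluded case the displacement is of order $\sqrt t$. They conjectured linear growth in the other cases; see the discussion in Wang [21, 22]. Theorem 1 proves this for constant forces.

The closest earlier results are those of Loulakis [15], who proved the Einstein relation for $d\ge3$, and of Wang [21], who proved limit theorems for a one-dimensional variant in which particles are removed once they pass the tracer. Lebowitz and Rost [14] treat forces which vanish as time grows. To our knowledge, Theorem 1 is new in every dimension and Theorem 3 is new for $d=2$.

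The difficulty is that $\nu$ is not invariant for $\lambda\neq0$ and the bath has no spectral gap. Our starting point is the central idea of Chen, Hinz and Teplyaev [4]: on a network without translation invariance, effective resistance lets one replace local occupation variables by block densities. They use it on the Sierpinski gasket, and we use it on $V$. There are four steps.

*A resistance inequality.* The force acts as a battery between the sites $z$ and $-z$, and the bath closes the circuit with resistance $R(z,-z)<\infty$. Hence vacancies near the tracer force it to advance. Spectral bounds play a similar role for biased motion in static media [8]. Theorem 2 then follows by Davies' method of exponential weights [6].

*A density estimate.* The tracer conserves mass, so it enters the heat equation only as a dipole, and vacancies remain available. Compare the multiscale argument in [17] for a walker which does not affect the bath. For $d=1$ we also use Widman's hole-filling iteration [23].

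*An approximate renewal structure.* We adapt the regeneration times of Sznitman and Zerner [19]. Marked agents appear in [1, 9], again for walkers which do not affect the bath, and an exponential norm like our $\Psi$ appears in [5].

*Linear response.* We combine an entropy bound, as in [15], with a decomposition of vector fields in the spirit of Varadhan [20]. The expansion by degree follows [11].

**A resistance inequality for the driven system.** From now on $\lambda\ne0$. Let $z_0$ maximize $\lambda\cdot z$ over $\mathcal N$. Then $\lambda\cdot z_0>0$ and $\mathbb Zz_0\ne\mathbb Z^d$. Put
$$\sigma(\xi)=\sum_{z\in\mathcal N}(1-\xi(z)),\qquad J=\sum_{z}c_z(e^{\lambda\cdot z}-1),\qquad \mathcal A(f)=\mathcal E(f)+\nu[Jf^2].$$
Thus $\mathcal A$ is the form of the self-adjoint operator $A=-L_0+J$. On $[0,t]$ the density of $\mathbb P^\lambda$ with respect to $\mathbb P^0$ is $\exp(\lambda\cdot X_t-\int_0^tJ(\xi_s)ds)$. For bounded $W$, the Feynman–Kac formula gives
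$$\mathbb E\exp\Big(-\lambda\cdot X_t+\int_0^tW(\xi_s)\,ds\Big)=\nu\big[e^{-t(A-W)}1\big].\tag{5}$$

**Lemma 1.** *For every $x\in V$,*
$$\nu[(1-\xi(x))f^2]\le C\,(1+R(z_0,x))\,\mathcal A(f).\tag{6}$$
*Consequently, if $\alpha\ge0$ and $\sum_x\alpha(x)|x|<\infty$, there is $c_\alpha>0$ such that for all $t$*
$$\mathbb E\exp\Big(-\lambda\cdot X_t+c_\alpha\int_0^t\sum_{x\in V}\alpha(x)(1-\xi_s(x))\,ds\Big)\le1.\tag{7}$$

*Proof.* Let $g(x)=\|(1-\xi(x))f\|$. The map $T_z$ sends $\{\xi(z)=0\}$ onto $\{\xi(-z)=0\}$. By Cauchy–Schwarz,
$$
\begin{aligned}
\mathcal A(f)-\mathcal E^{\rm ex}(f)&=\sum_z\nu\big[c_z\big(e^{\lambda\cdot z}f^2-f\cdot(f\circ T_z)\big)\big]\\
&\ge\tfrac12\sum_zq_0(z)\big(e^{\lambda\cdot z/2}g(z)-e^{-\lambda\cdot z/2}g(-z)\big)^2.
\end{aligned}
$$
In particular $\mathcal E^{\rm ex}\le\mathcal A$. The triangle inequality and (3) give $(g(x)-g(y))^2\le2R(x,y)\mathcal A(f)$.

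Hence both $|g(z_0)-g(-z_0)|$ and $|e^{\lambda\cdot z_0}g(z_0)-g(-z_0)|$ are at most $C\mathcal A(f)^{1/2}$. Since $\lambda\cdot z_0>0$, the same bound holds for $g(z_0)$. Comparing $g(x)$ with $g(z_0)$ proves (6).

By (2) and (6), the function $W=c_\alpha\sum_x\alpha(x)(1-\xi(x))$ satisfies $A-W\ge0$ for small $c_\alpha$. Now (5) gives (7). ∎

*Proof of Theorem 2.* Let $f_t=e^{-tA}1$. Then $\|f_t\|\le1$ and $\mathbb P(\lambda\cdot X_t\le0)\le\nu[f_t]$. For large $n$ and small $\delta>0$ define
$$\Phi=\sum_{x\in V}(1-|x|/n)_+(1-\xi(x)),\qquad\psi=\delta n^{1-d}\min\big((\Phi-\Phi_0)_+,\Phi_0\big),$$
where $\Phi_0=\nu[\Phi]/3\asymp n^d$. The maximum $\psi_*$ of $\psi$ is of order $\delta n$.

A jump changes $\psi$ by at most $C\delta$. At most $Cn^d$ bonds change $\psi$, each by at most $C\delta n^{-d}$. For $F=F_t=e^\psi f_t$ we obtain
$$
\begin{aligned}
-\tfrac12\tfrac d{dt}\|F\|^2&=\mathcal A(F)-\sum_b\nu\big[c_b(\cosh\nabla_b\psi-1)\,F\cdot(F\circ T_b)\big]\\
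&\ge\mathcal A(F)-C\delta^2\,\nu[(\sigma+n^{-d})F^2].
\end{aligned}
$$
By (6), $\nu[\sigma F^2]\le C\mathcal A(F)$. Since $F=f_t$ on $\{\Phi<\Phi_0\}$, (2) and (6) also give
$$\|F\|^2-1\le\nu[\Phi F^2]/\Phi_0\le Cr(n)\mathcal A(F).$$
For a small fixed $\delta$ it follows that $\frac d{dt}\|F\|^2\le-c(\|F\|^2-2)/r(n)$. Therefore $\|F_t\|^2\le e^{2\psi_*-ct/r(n)}+2$, and
$$\nu[f_t]\le e^{-\psi_*}\|F_t\|+\nu(\Phi<2\Phi_0)^{1/2}\le e^{-ct/r(n)}+Ce^{-cn}.$$
Taking $n=\sqrt t$ for $d=1$, and $n=t$ for $d\ge2$, proves the first inequality.

For the second, let $N$ be the number of agents that visit $\mathcal N\cup\{0\}$ by time $t$. If all of them initially carry particles, the tracer does not move. By Jensen's inequality this has probability at least $\rho^{\mathbb EN}$.

The total time spent by agents at a given site during $[0,2t]$ is $2t$. An agent that arrives by time $t$ contributes on average at least $\int_0^tp_s(0)ds\asymp r(\sqrt t)$. Thus $\mathbb EN\le Ct/r(\sqrt t)$. ∎

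**The density near the tracer.** To use (7) we must find vacancies. In one dimension this requires a preliminary bound on the activity of the tracer in a small region.

**Lemma 2.** *Let $d=1$. There is $\gamma>0$ such that for every initial configuration, every $x\in\mathbb Z$ and every $u\ge1$, with probability at least $1-\varepsilon(u)$,*
$$\int_0^u\sigma(\xi_s)\mathbf 1\{|X_s-x|\le u^{2/3}\}\,ds\le Cu^{1-\gamma}.$$

*Proof.* We may assume that $u$ is large and $X_0=0$. For $u^{2/3}\le b\le u$ and $t\le u$ consider the event
$$E=\Big\{\sup_{s\le t}|X_s|\le4b,\ \int_0^t\sigma(\xi_s)ds\ge Kb\Big\}.$$
Let $G$ be the event that no agent from outside $[-6b,6b]$ enters $[-5b,5b]$ by time $u$. It has probability at least $1-\varepsilon(u)$.

The event $E\cap G$ depends on the initial configuration only in $[-6b,6b]$, and every configuration there has $\nu$-probability at least $e^{-Cb}$. By (7), from any initial configuration $E$ has probability at most
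$$\varepsilon(u)+e^{Cb}\,\mathbb P(E)\le\varepsilon(u)+e^{Cb+4|\lambda|b-cKb}.$$
This is $\varepsilon(u)$ for a large fixed $K$.

Apply the Markov property and a union bound over integer starting times, integer durations and the values $b=2^iu^{2/3}\le u$. With probability $1-\varepsilon(u)$, we have $\int_I\sigma(\xi_s)ds\le Cb$ on every interval $I\subset[0,u]$ throughout which $|X_s-x|\le2b$.

Let $a(b)=\int_0^u\sigma(\xi_s)\mathbf 1\{|X_s-x|\le b\}ds$. Let $N(b)$ count the trips from $\{|X-x|\le b\}$ to $\{|X-x|>2b\}$ completed by time $u$. We have just shown that $a(b)\le Cb(N(b)+1)$.

Each trip contains at least $b/\ell-1$ jumps made from sites with $b<|X-x|\le2b$. The number of such jumps has compensator at most $C(a(2b)-a(b))$. By Freedman's martingale inequality, it exceeds its compensator by more than $u^{2/3}$ with probability $\varepsilon(u)$. Hence
$$a(b)\le C\big(a(2b)-a(b)+b\big),$$
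and so $a(b)\le\vartheta\,a(2b)+b$ for a constant $\vartheta\in(\frac12,1)$.

Iterate this $j=\lfloor\frac13\log_2u\rfloor$ times and use $a\le Cu$. We get $a(u^{2/3})\le C\vartheta^ju+C(2\vartheta)^ju^{2/3}\le C\vartheta^ju$, as required. ∎

Define the smoothed density around the tracer by $\varrho_n(\xi)=p_n(0)+\sum_{x\in V}p_n(x)\xi(x)$.

**Lemma 3.** *There is $\gamma>0$ such that for all $t\ge0$ and $n\ge1$,*
$$\mathbb P\big(|\varrho_n(\xi_t)-\rho|>Cn^{-\gamma}\big)\le\varepsilon(n).$$
*For $d\ge2$ the constants are uniform in $|\lambda|\le1$.*

*Proof.* For $0\le s\le t$ let $F_s(x)=\sum_yp_{n+t-s}(y-x)\eta_s(y)$, so that $\varrho_n(\xi_t)=F_t(X_t)$. For $q=p$ and fixed $x$, this would be a martingale in $s$. In general it is a martingale plus the time integral of
$$\sum_z(q(z)-p(z))(1-\xi_s(z))\,\big[p_{n+t-s}(X_s+z-x)-p_{n+t-s}(X_s-x)\big].\tag{8}$$

For $u=n,2n,4n,\dots$ let $I_u=\{s\in[0,t]:u\le n+t-s\le2u\}$. Condition on the whole history of the process up to the beginning of $I_u$.

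On $I_u$ the martingale has jumps at most $C/u$, by (1). Its predictable quadratic variation is at most
$$C\int_u^{2u}\sum_{y,z}p(z)\big(p_{u'}(y+z)-p_{u'}(y)\big)^2du'\le C\sum_yp_u(y)^2\le Cu^{-1/2}.$$
By Freedman's inequality, its increment exceeds $u^{-1/8}$ in absolute value with probability $\varepsilon(u)$.

For $d\ge2$, the integral of (8) over $I_u$ is deterministically $O(u^{-1/2})$, by (1). For $d=1$, the times with $|X_s-x|>u^{2/3}$ contribute $\varepsilon(u)$. By (1) and Lemma 2, the other times contribute $O(u^{-\gamma})$ with probability $1-\varepsilon(u)$. We take $\gamma\le1/8$.

With probability $1-\varepsilon(u)$, the point $X_t$ lies within distance $u^2$ of the tracer's position at the beginning of $I_u$. Let $B_u(t)$ be the event that the increment of $s\mapsto F_s(X_t)$ over $I_u$ exceeds $Cu^{-\gamma}$ in absolute value. A union bound over the $O(u^{2d})$ possible points gives
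$$\mathbb P\big(B_u(t)\mid\text{history up to time }(t-2u)_+\big)\le\varepsilon(u).\tag{9}$$

Similarly, Hoeffding's inequality and a union bound over $|x|\le(n+t)^2$ show that
$$B_*(t)=\{|F_0(X_t)-\rho|>C(n+t)^{-1/8}\}$$
has probability at most $\varepsilon(n+t)$. Outside $B_*(t)\cup\bigcup_uB_u(t)$, summing the increments gives $|\varrho_n(\xi_t)-\rho|\le Cn^{-\gamma}$.

For $d\ge2$ we used only an upper bound on $q$, which gives the uniformity. ∎

**Proposition 1.** *There is $v_0>0$ such that $\mathbb P(\lambda\cdot X_T\le v_0T)\le\varepsilon(T)$ for all $T\geq 1$.*

*Proof.* Fix a large $n$. We bound the measure of the set of $t\in[T/2,T]$ at which one of the events above occurs. By Markov's inequality, $B_*$ and the events $B_u$ with $u\ge\sqrt T$ together account for measure at most $T/8$, except with probability $\varepsilon(T)$.

For $u<\sqrt T$, let $Y_j\in[0,1]$ be the fraction of $t\in[2uj,2u(j+1)]$ for which $B_u(t)$ occurs. It is determined at time $2u(j+1)$. By (9), its conditional mean at time $2u(j-1)$ is at most $\varepsilon(u)$.

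Apply Azuma's inequality separately to even and odd $j$. The event $B_u$ then accounts for measure at most $CT(\varepsilon(u)+u^{-1/4})$, except with probability $2\exp(-cTu^{-3/2})\le\varepsilon(T)$. The sum of these measures over $u=n,2n,\dots$ is at most $T/8$ when $n$ is large.

Thus, with probability $1-\varepsilon(T)$, we have $1-\varrho_n(\xi_t)\ge(1-\rho)/2$ on a set of times of measure at least $T/4$. Since $1-\varrho_n(\xi)=\sum_{x\in V}p_n(x)(1-\xi(x))$, the claim follows from (7) and Markov's inequality. ∎

**Approximate renewal structure.** Let $H=\{x:\lambda\cdot x<-L\}$, and let $\zeta$ be the first time at which an agent that started in $H$ is touched.

**Lemma 4.** *For large $L$ we have $\mathbb P(\zeta=\infty)\ge\frac12$ and $\mathbb P(m<\zeta<\infty)\le\varepsilon(m)$.*

*Proof.* Use Proposition 1 and Poisson bounds on the number of attempts. With probability $1-\varepsilon(j)$, all touches during $[j,j+1]$ take place in $\{x:\lambda\cdot x\ge v_0j/2,\ |x|\le j^2\}$.

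An agent starting at $y$ with $\lambda\cdot y\le0$ must travel at least $\max(cj,|y|-j^2)$ by time $j+1$ to reach this set. The sum of these probabilities over $y$ is $\varepsilon(j)$.

Summing over $j$ gives the second claim. It also shows that almost surely only finitely many such agents are ever touched, which gives the first. ∎

Fix this $L$. Call a time $s$ *fresh* if every marked agent, other than the one at $X_s$, lies in $X_s+H$. To find fresh times, define for $0<\kappa\le1$
$$Z_s=\sum_xe^{\kappa\lambda\cdot x},\qquad\Psi_s=e^{-\kappa\lambda\cdot X_s}Z_s\ge1,$$
where the sum runs over the sites of the agents marked at time $s$.

**Lemma 5.** *There are $\kappa$ and $M$ such that, with probability at least $1-\varepsilon(t)$, the set $\{s\le t:\Psi_s\le M\}$ has Lebesgue measure at least $t/M$.*

*Proof.* The motion of the marked agents gives $Z$ the drift $\beta Z$, where $\beta=\sum_zp(z)(e^{\kappa\lambda\cdot z}-1)\le C\kappa^2$ by symmetry. New agents are marked at a bounded rate, within distance $\ell$ of the tracer. Therefore
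$$Z_t\exp\Big(-\beta t-C\int_0^t\Psi_s^{-1}ds\Big)$$
is a nonnegative supermartingale starting from $1$.

Choose $\kappa$ with $\beta\le\kappa v_0/4$. With probability $1-\varepsilon(t)$, this supermartingale is at most $e^{\kappa v_0t/4}$ and $Z_t\ge e^{\kappa\lambda\cdot X_t}\ge e^{\kappa v_0t}$. Then $\int_0^t\Psi_s^{-1}ds\ge2t/M$ for a constant $M$. It remains to use $\Psi^{-1}\le M^{-1}+\mathbf 1\{\Psi\le M\}$. ∎

**Lemma 6.** *There are $k\in\mathbb N$ and $c>0$ with the following property. Let $S$ be a finite stopping time with $\Psi_S\le M$, and let $z\in\mathcal N\cup\{0\}$ satisfy $\lambda\cdot z\ge0$. Then*
$$\mathbb P\big(S+1\text{ is fresh},\ X_{S+1}-X_S=kz_0+z\mid\mathcal F_S\big)\ge c.$$

*Proof.* Put the origin at $X_S$. In unit time the expectation of $e^{\kappa\lambda\cdot x}$ for one agent grows by a factor at most $C_0\ge1$, even if some bonds are switched off. Define $h$ by $e^{\kappa h}=2C_0M$. At time $S$ all marked agents satisfy $\lambda\cdot x\le h$.

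Since $\mathbb Zz_0\ne\mathbb Z^d$, for large $k$ we can fix at least $1+(h+L)/(\lambda\cdot z_0)$ *storage sites* outside $\mathbb Zz_0$ in the slab
$$h<\lambda\cdot x<k\lambda\cdot z_0-L.$$
Their agents are unmarked. Consider the path $z_0,2z_0,\dots,kz_0$, followed by $kz_0+z$ if $z\ne0$. Prescribe the following moves.

1. Exchange each marked agent on the path with the agent at an unused storage site. There are at most $h/(\lambda\cdot z_0)$ of them.
2. Let the tracer run along the path.
3. Exchange each agent on the path with $\lambda\cdot x\ge k\lambda\cdot z_0-L$, except the one at the tracer, with the agent at an unused storage site.

Because $V$ is connected, each exchange is a product of swaps along bonds avoiding the tracer. This product restores all other agents and marks none.

There are finitely many such prescriptions, so they all take place in a fixed ball $B$. With probability at least $c$, the attempt clocks and the clocks of the bonds meeting $B$ ring during $[S,S+1]$ exactly as prescribed. After step 1 the agents on the path are unmarked, so the path is vacant with probability at least $(1-\rho)^{k+1}$.

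The marked agents outside $B$ move by the remaining clocks, which are independent of these. By Markov's inequality they all end in $\{\lambda\cdot x\le h\}$ with probability at least $\frac12$. When all this happens, $S+1$ is fresh. ∎

*Proof of Theorem 1.* The *record* of the process consists of the clocks and the initial values of the agents that are ever marked. Let $\mathbb Q$ be its law under $\mathbb P(\cdot\mid\zeta=\infty)$.

For a fresh stopping time $S$, let $\zeta_S$ be the time elapsed until the tracer next touches an agent which at time $S$ lies in $X_S+H$. Recenter at $X_S$ and replace the values in $H$ by independent Bernoulli$(\rho)$ variables. This gives a copy of the original process which is independent of $\mathcal F_S$. Its time $\zeta$ equals $\zeta_S$, and its tracer follows the true one before that time.

*Step 1: one regeneration.* Fix a large integer $m$. Let $S_1$ be the first time $s\ge m$ with $\Psi_s\le M$. Trial $i$ *succeeds* if $S_i+1$ is fresh and $\zeta_{S_i+1}=\infty$, and we then set $\tau=S_i+1$.

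Otherwise the trial ends at $S_i+1$ if that time is not fresh, and at $S_i+1+\zeta_{S_i+1}$ if it is. Let $S_{i+1}$ be the first time from then on with $\Psi\le M$. These are stopping times, and by Lemma 5 a new trial almost surely follows each failure.

By Lemmas 4 and 6, each trial succeeds with conditional probability at least $c$. With probability $1-\varepsilon(m)$ there are at most $m$ trials, and each failed one lasts at most $m+1$. In that case $\{s\le\tau:\Psi_s\le M\}$ has measure at most $m+m(m+1)$. Lemma 5 with $t=m^3$ now gives
$$\mathbb P\big(\tau\le m^3\text{, with at most }m^4\text{ tracer jumps in }[0,\tau]\big)\ge1-\varepsilon(m).\tag{10}$$

Call $(X_s)_{s\le\tau}$ the *block*. Decomposing according to the successful trial shows that the record after $\tau$ has law $\mathbb Q$, and is independent of the block and $\mathcal F_m$ jointly.

*Step 2: independent blocks.* The event $\{\zeta>m\}$ belongs to $\mathcal F_m$. So the conclusion of Step 1 also holds under $\mathbb P(\cdot\mid\zeta>m)$. By Lemma 4, this measure is within total variation distance $\varepsilon(m)$ of $\mathbb Q$.

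Let $\pi_m$ be the law of the block conditioned on $\{\zeta>m\}$ and on the event in (10). Under $\mathbb Q$, the joint law of the block and the remaining record is within $\varepsilon(m)$ of $\pi_m\otimes\mathbb Q$. We apply the same construction to the remaining record, and so on. The joint law of $j$ successive blocks is then within $j\varepsilon(m)$ of $\pi_m^{\otimes j}$.

Let $X^m$ be the concatenation of independent blocks with law $\pi_m$. Each has duration in $[m,m^3]$ and at most $m^4$ jumps, so $X^m$ moves by at most $Cm^6$ in time $m^3$. Discarding the first block of $X$, we obtain for each fixed $K$ a coupling with
$$\mathbb P\Big(\sup_{s\le m^K}|X_s-X_s^m|>Cm^6\Big)\le\varepsilon(m).\tag{11}$$

*Step 3: mean and covariance.* Write $\tau_i$ and $\Delta_i$ for the durations and displacements of the blocks of $X^m$. Put
$$v_m=\frac{\mathbb E\Delta_1}{\mathbb E\tau_1},\qquad\Gamma_m=\frac{\operatorname{Cov}(\Delta_1-v_m\tau_1)}{\mathbb E\tau_1},\qquad Y_j=\sum_{i\le j}(\Delta_i-v_m\tau_i).$$
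The summands are centered and bounded by $Cm^6$. If $N(t)$ is the first $j$ with $\tau_1+\dots+\tau_j>t$, then
$$X_t^m-v_mt=Y_{N(t)}+O(m^6).\tag{12}$$
Wald's identities and (11) give, for $1\le t\le m^K$,
$$\mathbb EX_t=v_mt+O(m^6),\qquad\operatorname{Cov}X_t=\Gamma_mt+O(m^{14}\sqrt t).$$
The exceptional event in (11) is negligible here by Cauchy–Schwarz, since both processes have fourth moments polynomial in $m$.

Compare these formulas for $m$ and $m+1$ at $t=m^K$. As $K$ is arbitrary, there are limits $v$ and $\Gamma$ with
$$|v_m-v|+|\Gamma_m-\Gamma|=O(m^{-K})\quad\text{for every }K.\tag{13}$$

*Step 4: convergence.* At scale $n$ take $m=\lfloor n^{1/100}\rfloor$. By (11)–(13) and Hoeffding's maximal inequality, $\mathbb P(|X_n-nv|>n^{2/3})$ is summable in $n$. The numbers of attempts in unit intervals are i.i.d. Poisson, so $X_t/t\to v$ almost surely. Proposition 1 gives $\lambda\cdot v\ge v_0$.

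The summands of $Y$ are $o(\sqrt n)$ and $\Gamma_m\to\Gamma$. By Donsker's theorem for triangular arrays, $n^{-1/2}Y_{\lfloor nt/\mathbb E\tau_1\rfloor}$ converges to Brownian motion with covariance $\Gamma$. Since $\tau_i\le n^{0.03}$, we also have $N(nt)\,\mathbb E\tau_1/n\to t$, locally uniformly in probability. The invariance principle follows from (11)–(13).

*Step 5: non-degeneracy.* Given $w\ne0$, choose $z\in\mathcal N$ with $\lambda\cdot z\ge0$ and $w\cdot z\ne0$. Condition on $\mathcal F_{S_1}$. By Lemmas 4 and 6, the first trial succeeds with displacement $kz_0$, and also with displacement $kz_0+z$, each with probability at least $c$. The value of $\tau$ is the same in both cases.

Hence, for large $m$, we have $|w\cdot(\Delta_1-v_m\tau_1)|\ge|w\cdot z|/2$ with $\pi_m$-probability at least $c/2$. It follows that $w\cdot\Gamma_mw\ge c_wm^{-3}$ with $c_w>0$. Now (13) with $K=4$ gives $w\cdot\Gamma w>0$. ∎

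**Linear response.** We first approximate an arbitrary vector field by local gradients and local divergence-free fields.

**Lemma 7.** *The fields $\nabla u+j$, where $u$ is a local function and $j$ is a local field with $\operatorname{div}j=0$, are dense in $\mathcal H$.*

*Proof.* Let $\psi\in\mathcal H$ be orthogonal to all such $j$. It suffices to show that $\psi$ is a limit of gradients of local functions.

The linear functional $\operatorname{div}\varphi\mapsto-\langle\psi,\varphi\rangle_{\mathcal H}$, for local $\varphi$, is well defined. Extend it linearly to all local functions. For finite $S\subset V$, let $U(S)$ be its value on the orthonormal basis element
$$\chi_S=\prod_{x\in S}\frac{\xi(x)-\rho}{\sqrt{\rho(1-\rho)}}.$$
We regard $U$ as the formal series $\sum_SU(S)\chi_S$. Composition with $T_b$ and multiplication by $c_b$ act on such series coefficient by coefficient. Testing on fields supported on $\{b,\bar b\}$ gives $c_b\nabla_bU=c_b\psi_b$.

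Let $U_k$ be the part of $U$ with $|S|=k$, and let $E_k=\mathcal E^{\rm ex}(U_k)$, computed from the coefficients. Each $T_b$ preserves the degree $k$, so $\sum_kE_k\le\|\psi\|_{\mathcal H}^2$.

*Step 1: shifts.* We claim that every series of degree $k$ satisfies
$$\|\nabla_zU_k\|^2=\sum_{|S|=k}(U(\theta_zS)-U(S))^2\le Ck\,\mathcal E^{\rm ex}(U_k).\tag{14}$$
Choose a translation-invariant total order with $z\succ0$, so that $\theta_zx\succ x$. Move the points $x\in S$ to $\theta_zx$ one at a time, in decreasing order. Each target is vacant, and an intermediate set together with the next point to be moved determines $S$.

By Cauchy–Schwarz the sum in (14) is at most $k\sum_x\|\nabla_{\{x,\theta_zx\}}U_k\|^2$. All these pairs are bonds except possibly $\{-z,z\}$, whose exchange is a product of a fixed number of bond swaps. This proves (14).

*Step 2: a fixed degree.* To each point of $(\mathbb Z^d)^k$ assign a $k$-tuple of distinct points of $V$ within distance $C_k$, leaving such tuples unchanged. This lifts $U_k$ to a function on $\mathbb Z^{dk}$. Neighboring points of $\mathbb Z^{dk}$ are assigned sets related by a bounded number of bond swaps, so the lift has finite Dirichlet energy.

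A function of finite energy on $\mathbb Z^{dk}$ is a limit in energy of finitely supported functions. Indeed, its orthogonal remainder is harmonic. The partial differences of this remainder are harmonic and square summable, hence zero.

Restrict the approximations to tuples of distinct points of $V$ and symmetrize. This gives local functions which converge to $U_k$ in the seminorm of $\mathcal E^{\rm ex}$. By (14), their gradients converge to $\nabla U_k$ in $\mathcal H$.

*Step 3: all degrees.* Let $a_K$ multiply degree $k$ by $\min(1,(2-k/K)_+)$. By Step 2, $\nabla(a_KU)$ is a limit of local gradients. Its bond components are $a_K\psi_b$, and they converge jointly to those of $\psi$. For a jump,
$$c_z\nabla_z(a_KU)=a_K(c_z\psi_z)+[c_z,a_K]\nabla_zU.$$
Multiplication by $c_z$ is bounded and changes the degree by at most one. By (14), the last term has squared norm at most $CK^{-2}\sum_{k\le2K+1}kE_k=O(1/K)$. Hence $\nabla(a_KU)\to\psi$ in $\mathcal H$. ∎

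*Proof of Theorem 3.* In this proof constants are uniform in $|\lambda|\le1$. Let $\mu_\lambda$ be a weak limit point, as $t\to\infty$, of the measures $t^{-1}\int_0^t\mathbb P^\lambda(\xi_s\in\cdot)\,ds$.

For a local field $\varphi$ and $\theta\in\mathbb R$, Cauchy–Schwarz gives
$$\theta\,\nu[f^2\operatorname{div}\varphi]\le|\theta|\,\mathcal E(f)^{1/2}\big(2\nu[f^2|\varphi|^2]\big)^{1/2}\le\mathcal E(f)+\tfrac{\theta^2}2\nu[f^2|\varphi|^2].$$
By Feynman–Kac,
$$\mathbb E^0\exp\int_0^t\big(\theta\operatorname{div}\varphi-\tfrac{\theta^2}2|\varphi|^2\big)(\xi_s)\,ds\le1.$$
The tracer's rates under $\mathbb P^\lambda$ and $\mathbb P^0$ differ by factors $1+O(|\lambda|)$, so the relative entropy on $[0,t]$ is at most $C|\lambda|^2t$. The entropy inequality yields
$$\theta\,\mu_\lambda[\operatorname{div}\varphi]\le\tfrac{\theta^2}2\mu_\lambda[|\varphi|^2]+C|\lambda|^2,\tag{15}$$
with $C$ independent of $\varphi$.

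We first show that $\mu_\lambda\to\nu$ as $\lambda\to0$. Let $f$ be local. In (15) take $\theta=\pm|\lambda|$, and let $\varphi$ equal $\nabla_bf$ on one bond $b$ and zero elsewhere. We get $\mu_\lambda[\nabla_bf]\to0$.

Since $V$ is connected, every limit point $\mu$ is exchangeable. By de Finetti's theorem it is a mixture of Bernoulli measures. The function $\varrho_n$ is continuous, so the uniform bound in Lemma 3 gives $\mu(|\varrho_n-\rho|>Cn^{-\gamma})\le\varepsilon(n)$ for all $n$. Letting $n\to\infty$ shows that $\mu=\nu$.

Now fix a unit vector $w$ and $\delta>0$. By Lemma 7 there are a local function $u$ and a local divergence-free field $j$ such that
$$\varphi=\omega^w+\nabla u-j\quad\text{satisfies}\quad\|\varphi\|_{\mathcal H}\le\delta.$$
The variables $X_t/t$, $t\ge1$, are bounded in $L^2$, so $\mathbb EX_t/t\to v(\lambda)$. Dynkin's formula for $w\cdot X_t+u(\xi_t)$ gives
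$$w\cdot v(\lambda)=\mu_\lambda[\operatorname{div}\varphi]+\sum_z(e^{\lambda\cdot z}-1)\,\mu_\lambda\big[c_z(\omega^w+\nabla u)_z\big].\tag{16}$$

We have $\mu_\lambda[|\varphi|^2]\to\nu[|\varphi|^2]\le2\delta^2$. Taking $\theta=\pm|\lambda|/\delta$ in (15) therefore bounds the absolute value of the first term of (16) by $(C\delta+o(1))|\lambda|$. The second term equals $2\langle\omega^\lambda,\omega^w+\nabla u\rangle_{\mathcal H}+o(|\lambda|)$.

Let $\Pi$ be the orthogonal projection onto the complement of the local gradients. Since $\Pi j=j$,
$$\|\omega^w+\nabla u-\Pi\omega^w\|_{\mathcal H}=\|\varphi-\Pi\varphi\|_{\mathcal H}\le\delta.$$
Polarizing (4) gives $2\langle\omega^\lambda,\Pi\omega^w\rangle_{\mathcal H}=w\cdot D\lambda$. Altogether,
$$\limsup_{\lambda\to0}|\lambda|^{-1}\,|w\cdot(v(\lambda)-D\lambda)|\le C\delta.$$
Since $\delta$ is arbitrary, the theorem follows. ∎

**Perspectives.** Together with [12], Theorem 1 gives an electrical explanation of the two regimes: the tracer is ballistic when the bath offers a finite resistance around it, and this fails only for nearest-neighbor jumps on $\mathbb Z$. Theorem 2 shows that the growth of the same resistance sets the cost of a jam. The following questions are not settled here.

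- Does Theorem 3 hold for $d=1$? The only missing step is $\mu_\lambda\to\nu$, because our exponent in Lemma 2 degenerates as $\lambda\to0$.
- What happens for tracer rates with non-zero mean which are not of the form $q_0(z)e^{\lambda\cdot z}$?
- Is $v$ a smooth function of $\lambda$ and $\rho$?
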